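\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

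\begin{document}
\title[The strong monodromy conjecture]{A categorical trace formula for isolated singularities, and the strong monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Igusa's strong monodromy conjecture: for a polynomial $f$ in any number of variables over a number field, and for almost all primes, the real parts of the poles of the $p$-adic zeta functions of $f$ are roots of its Bernstein--Sato polynomial. The conjecture of Denef and Loeser on the topological zeta function follows.

We lift the trace formula for the Milnor fiber of an isolated singularity to an isomorphism between the homology of certain jet spaces and twisted Hochschild cohomology of the Fukaya--Seidel category. Each pole then yields an object which is periodic under the monodromy up to a shift. A stability condition relates this shift to the exponents of oscillatory integrals.
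\end{abstract}
\maketitle

\section{Introduction}
Let $f$ be a non-constant polynomial in $n$ variables over a number field $k$, and let $b_f$ be its Bernstein--Sato polynomial. Let $K\supset k$ be a $p$-adic field, with valuation ring $R$ and maximal ideal $\mathfrak p$. For $a\in R^n$ and a character $\chi$ of $R^\times$, Igusa's zeta function is
$$Z_a(f,\chi;s)=\int_{a+\mathfrak pR^n}\chi(\mathrm{ac}\,f(x))\,|f(x)|^s\,dx .$$
The strong monodromy conjecture \cite[2.3.1]{De} predicts that, outside a finite set of primes $p$, the real part of every pole of $Z_a(f,\chi;s)$ is a root of $b_f$. We prove it for all $f$ (Theorem \ref{main}). As a consequence, the poles of the topological zeta function of a complex polynomial are roots of $b_f$, and give eigenvalues of the monodromy, as conjectured in \cite{DL92} (Corollary \ref{top}).

Loeser proved the conjecture for plane curves \cite{Lo88}, and for non-degenerate polynomials under a non-resonance condition \cite{Lo90}. It is known for hyperplane arrangements \cite{DY,Wu}, and for poles of order $n$ or $n-1$ of the motivic and topological zeta functions \cite{NX,Es}. The introductions of \cite{Es,CR} list further cases, mostly of the weaker statement about eigenvalues. We do not treat the finitely many exceptional primes, the multiplicities of the poles, or the version of the conjecture with coefficients in the Grothendieck ring of varieties itself.

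Our starting point is Nicaise's trace formula \cite{Ni}, which generalizes a theorem of Denef and Loeser \cite{DL02}. For the analytic Milnor fiber, it identifies the Euler characteristics of the coefficients of the Weil generating series with the traces of the powers of the monodromy. That series is a normalization of the motivic zeta function. However, the Euler characteristic sends the class $\mathbb L$ of the affine line to $1$, and so forgets where the poles are. For an isolated singularity we replace the trace formula by an isomorphism of graded vector spaces. The monodromy becomes an autoequivalence $U$ of the Fukaya--Seidel category, and $\mathbb L$ becomes a shift by $2$.

Several ideas in the proof have a history. A comparison between contact loci and Floer theory was conjectured by Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BBLN}, whose filtration we use. Collisions of jets are familiar from the theory of factorization \cite{KV}. Twisted open--closed maps were proposed by Seidel \cite{Se18}, our argument with annuli is modelled on Abouzaid's \cite{Ab}, and Koszul objects come from the theory of supports \cite{BIK}. The expectation that periods are central charges of stability conditions is discussed in \cite{Jo,OT}, and the case of $A_2$ is treated in \cite{BQS}. Cho and Ryu \cite{CR} proposed to approach the monodromy conjecture through graded Lagrangians, and did so for irreducible curves.

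The paper is organized as follows. In Section \ref{sec-jets} we attach to an isolated singularity a finitely generated graded module whose support controls the poles. In Section \ref{sec-trace} we identify this module with Hochschild cohomology (Theorem \ref{trace}). In Section \ref{sec-per} we deduce that a pole of real part $-\sigma\neq-1$ gives a non-zero object on which some power $U^l$ acts as the shift $[-2l\sigma]$. In Section \ref{sec-stab} we construct stability conditions, first for deformations with only $A_1$ and $A_2$ points, and then everywhere by an extension theorem of Hartogs type. For arbitrary $f$ we apply these results to $f+h$, with $h$ a generic form of large degree $M$. In Section \ref{sec-bern} we show that the numbers $-\sigma$ obtained in this way lie within $O(1/M)$ of the roots of $b_f$. In Section \ref{sec-main} we compare the zeta functions of $f$ and $f+h$.

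\subsection*{Notation and conventions}
Adding unused variables, we assume $n\geq3$. Unless stated otherwise, $k$ is a finitely generated subfield of $\C$. A statement about $f\in k[x]$ holds for \emph{almost all reductions} if there is a finitely generated subring of $k$, containing the coefficients of $f$, such that it holds for the image of $f$ under every homomorphism from this ring to a finite field $\F_q$.

Suppose that $f(0)=0$, and let $\chi$ be a character of $\F_q^\times$. Extend $\chi$ to a function $\chi^*$ on $\F_q$ with sum zero. View $\chi^*$ as a function on $\F_q[[z]]$ by reduction, and extend it by zero to $\F_q((z))$. Integrating over $(z\F_q[[z]])^n$, we put
$$Z(f,\chi;T)=\int\chi(\mathrm{ac}\,f)\,T^{\ord f}dx,\qquad e_m(f,\chi)=\int\chi^*(z^{1-m}f(x))\,dx .$$
The series $\sum_{m\ge1}e_mT^{m-1}$ equals $Z(T)$ if $\chi\ne1$, and
$$\frac{(q-T)Z(T)-(q-1)Z(1)}{1-T}$$
if $\chi=1$. By Denef's formula \cite[3.4]{De}, for almost all reductions the sequence $(e_m)_{m\geq2}$ is an exponential polynomial $\sum_aP_a(m)a^m$, of order bounded independently of $q$ and $\chi$. We call $\sigma$ an \emph{exponent} if $P_a\neq0$ for some $a$ with $|a|=q^{-\sigma}$. Thus, if $Z(f,\chi;q^{-s})$ has a pole of real part $-\sigma\ne-1$, then $\sigma$ is an exponent.

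In Sections \ref{sec-jets}--\ref{sec-stab}, $F\in k[x]$ is a polynomial such that the origin is the unique singular point of the hypersurface $F=0$. Its Milnor number is $\mu$.

\section{The vanishing homology of jet spaces}\label{sec-jets}
In this section, coefficients are $\Z$ or $\F_2$.

\subsection{Definition}
Let $Y\subset\C[[z]]^n$ be the inverse image of a locally closed semi-algebraic subset $Y'$ of $(\C[z]/z^d)^n$. We write $\sH^i(Y)=H^{BM}_{2nd-i}(Y')$. This does not depend on $d$.

\begin{definition}
For $m\geq2$, let $Y_m$ be the set of arcs $x$ such that $F(x)\equiv yz^{m-1}\bmod z^m$ for some $y\in\C$ with $\Re y\geq0$. We put $A_m=\sH^*(Y_m)$ and $A=\bigoplus_{m\geq2}A_m$.
\end{definition}

\begin{lemma}\label{local}
The group $A_m$ does not change if we intersect $Y_m$ with a small open ball around the zero jet.
\end{lemma}
\begin{proof}
The dualizing complex of $Y_m$ is conic for the action $z\mapsto tz$, $t>0$. Its cohomology can therefore be computed after restriction to the constant jets. Near a non-zero constant jet, $Y_m$ is a manifold with boundary, and the jet lies on the boundary. So the restriction is supported at zero.
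\end{proof}

\subsection{Collision operators}
Choose a projective log resolution $X'\to\mathbb A^n_k$ of $F$ which is an isomorphism outside the origin. Write $\sum_{i\in I}N_iE_i$ for the divisor of $F$, and $\sum(\nu_i-1)E_i$ for the relative canonical divisor. The $E_i$ are smooth, but need not be geometrically connected. The resolution is the blow-up of an ideal $\mathfrak a$. Multiplying $\mathfrak a$ by $F$, we arrange that it vanishes exactly on $\bigcup E_i$.

For $\kappa\in\N^I$, let $C(\kappa)$ be the set of arcs whose lift has contact order $\kappa_i$ with $E_i$ for all $i$. Let $1_i$ be the standard basis of $\Z^I$. A \emph{datum} is a pair $(W,l)$, where $W$ is the closure of $C(e1_i)$ for some $i\in I$ and $e\geq1$, and $l\in\{0,eN_i\}$. The complex codimension of $W$ is $e\nu_i$.

Fix $m\geq2$ and data $(W_j,l_j)$, $j=1,\dots,r$. Choose points $a_j\in\C$ very close to $-1/2$, with distinct arguments. For $t\in\prod_j[0,a_j]$, put $p_t=z^m\prod_j(z-t_j)^{l_j}$. For $d\gg0$, let $\cY$ be the set of pairs $(t,x)$, with $x$ a vector of polynomials modulo $z^d\prod_j(z-t_j)^d$, such that
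$$F(x)\equiv y\,p_t/z \bmod p_t,\qquad \Re y\geq0 .$$
For $J\subset\{1,\dots,r\}$, consider the face where $t_j=a_j$ for $j\notin J$. Over it, $\cY$ is the product of a family $\cY_J$ over $\prod_{j\in J}[0,a_j]$ and the spaces of jets at the points $a_j$, $j\notin J$, with $\ord F\geq l_j$. Products with the cycles $W_j$ make the complexes of semi-algebraic Borel--Moore chains of the $\cY_J$ into a commutative cube. We grade these complexes by codimension relative to the ambient fibers, and denote the total complex by $\Kos_m$.

If we prescribe which $t_j$ are non-zero, we get a product of half-open intervals over which $\cY_J$ is trivial. Hence $\cY_J$ has the homology of its fiber over $t=0$. Up to a small rotation of the half-plane, this fiber is $Y_{m+l_J}$, where $l_J=\sum_{j\in J}l_j$. So each datum defines an operator $A_m\to A_{m+l}$, and these operators commute.

We denote by $P_{i,e}$ the operator with $l=eN_i$, and put $P_i=P_{i,1}$. We denote by $Q_i$ the operator with $e=1$ and $l=0$. It is zero on $A$, since $W$ is a boundary in the affine space of all jets.

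We filter the cube by the order of $\mathfrak a$ along $x$, summed over the distinct points among $0$ and the $t_j$. This function is upper semi-continuous. The codimension of the locus where it is at least $b$ tends to infinity with $b$, so the filtration is finite in each degree. In any given range of degrees, we take $d$ large compared with the orders which occur.

\begin{lemma}\label{graded}
The associated graded complex for $A_m$ has homology $\bigoplus_\kappa A_m(\kappa)$, where $A_m(\kappa)=\sH^*(Y_m\cap C(\kappa))$. This group vanishes unless $N\cdot\kappa\geq m-1$. A datum as above acts by maps
$$A_m(\kappa)\to A_{m+l}(\kappa+e1_i).$$
Such a map is an isomorphism if $\kappa_i>0$ and either $l=eN_i$ or $N\cdot\kappa\geq m$.
\end{lemma}
\begin{proof}
On a level set of the order function, the pull-back of $\mathfrak a$ by $x$ is generated by a monic polynomial of fixed degree. This polynomial depends continuously on $(t,x)$. Dividing the generators of $\mathfrak a$ by it, we see that the lift of $x$ to $X'$ is continuous in $(t,x)$, after a bounded loss in the order of the jet. So the total contact vector is locally constant. This gives all assertions but the last.

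Let $V\to[0,a_1]$ be the family of jets whose lift pulls $E_h$ back to the divisor $\kappa_h[0]+e\delta_{hi}[t]$, for all $h$. Let $V'$ be the family of jets on $X'$ with this property. The map $V'\to V$ is a locally trivial fibration in affine spaces, and two jets in one fiber agree to high order. This is the change of variables lemma \cite[3.4]{DL99}, \cite[\S3]{BBLN}. Its proof is unchanged when the power of $z$ given by the Jacobian is replaced by a monic polynomial.

Let $S$ be the support of $\kappa$, which contains $i$. Let $T$ be the product of the punctured normal bundles of the $E_h$, $h\in S$, over the open stratum $E_S^o$. Divide a local equation of $E_h$ along the jet by $z^{\kappa_h}(z-t)^{e\delta_{hi}}$, and evaluate at $z=0$. This defines a map $V'\to T\times[0,a_1]$, which factors through $V$. In local coordinates one sees that it is a submersion. Its fibers over $t=0$ are affine spaces. Those over $t\neq0$ are products of an affine space with the space of jets at $t$ of contact vector $e1_i$. Moreover, $y=0$ on $V$ if $N\cdot\kappa\geq m$, and $y$ is a function on $T$ if $N\cdot\kappa=m-1$ and $l=eN_i$.

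Hence source and target are both identified, by pull-back, with the Borel--Moore homology of $T\cap\{\Re y\geq0\}$. For a cycle $\alpha$ on this set, the inverse image of $\alpha\times[0,a_1]$ in $V$ shows that our map is the identity.
\end{proof}

\begin{prop}\label{fg}
\begin{enumerate}
\item The module $A$ is finitely generated over the polynomial ring in the $P_i$, $i\in I$.
\item For all $e\geq1$ and $m\geq2$, the complex $\Kos_m$ associated to $(P_{i,e})_{i\in I}$ is acyclic.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For all but finitely many non-zero terms $A_m(\kappa)$, some $\kappa_i$ is large. By Lemma \ref{graded}, such a term lies in the image of $P_i$ if $m\geq N_i+2$, and in the image of $Q_i$ otherwise. So $\bigoplus A_m(\kappa)$ is finitely generated over the polynomial ring in the $P_i$ and $Q_i$. The same holds for its subquotient $\mathrm{gr}\,A$, and hence for $A$. But the $Q_i$ vanish on $A$.

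(2) The associated graded cube splits into cubes with terms $A_{m+l_J}(\kappa+e\sum_{i\in J}1_i)$, for $\kappa\in\Z^I$. All these terms vanish unless $N\cdot\kappa\geq m-1\geq1$. In that case $\kappa_i>0$ for some $i$, and all edges in direction $i$ are isomorphisms.
\end{proof}

\subsection{Relation to the zeta function}
\begin{prop}\label{poles}
Let $J\subset I$. Suppose that $A/(P_j)_{j\in J}A$ is finite, with coefficients in $\F_2$. Then for almost all reductions and all $\chi$, every exponent of $e_m(F,\chi)$ is of the form $\nu_j/N_j$ with $j\in J$.
\end{prop}
\begin{proof}
The module $A(\Z)/2$ is a submodule of $A(\F_2)$, which is finitely generated over $\F_2[P_j]_{j\in J}$. Hence $A(\Z)/(P_j)_{j\in J}$ is torsion in large degrees, and $A(\Q_2)$ is finitely generated over $\Q_2[P_j]_{j\in J}$.

Let $Y_m^0$ and $Y_m^1$ be the subvarieties $y=0$ and $y=1$ of $Y_m$. The long exact sequence of the closed subset $Y^0_m$ shows that the kernel and cokernel of the specialization map
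$$\textstyle\bigoplus_m\sH^*(Y^1_m)\to\bigoplus_m\sH^*(Y^0_m)$$
are subquotients of $A$. So with coefficients in $\Q_2$, they are finitely generated over $\Q_2[P_j]_{j\in J}$.

The group $\widehat\mu\rtimes\mathrm{Gal}(\bar k/k)$ acts on both sides, with $\widehat\mu$ acting through the monodromy of $y$. The specialization map and the $P_j$ commute with this monodromy. They are also Galois equivariant, with the Tate twist $\nu_j$ for $P_j$. Indeed, they are composed of products with algebraic cycles and of specializations in one-parameter families over $k$ which are trivial over $\mathbb G_m$ after a Kummer base change. The Koszul complex of the $P_j$ now shows that
$$\prod_{j\in J}(1-\mathbb L^{-\nu_j}T^{N_j})\cdot\sum_m([Y^1_m]-[Y^0_m])\,\mathbb L^{-nm}T^m$$
is a polynomial over the Grothendieck ring of $2$-adic representations of this group. Here we use jets modulo $z^m$.

A Frobenius element twisted by a root of unity counts the points with a given value $y\in\F_q^\times$. Jets which are not based at the origin contribute zero to the difference. So for almost all reductions, any given coefficient of large degree of
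$$\prod_{j\in J}(1-q^{-\nu_j}T^{N_j})\sum_me_m(F,\chi)T^m$$
vanishes. These coefficients satisfy a linear recurrence of bounded order, so it suffices to consider finitely many of them.
\end{proof}

\section{The categorical trace formula}\label{sec-trace}
From now on, coefficients are $\F_2$, and Floer complexes are graded by means of $dx=dx_1\wedge\dots\wedge dx_n$.

\subsection{The Fukaya--Seidel category}
Let $\B$ be a Milnor ball for $F$, and let $0<\delta\ll\eta\ll1$. Let $F_c=F+c$ be a Morsification with $|c|<\delta$ on $\B$, whose critical values on $\B$ lie in the disc $D_\delta$ of radius $\delta$. Choose a distinguished basis of vanishing paths to a point $*\in D_\delta$. Continue them through $*$, where they cross, to disjoint paths ending on the circle of radius $\eta$. Outside $D_\delta$, these are to be rays with distinct arguments very close to $0$. Let $L_1,\dots,L_\mu$ be the graded thimbles over these paths, for the standard symplectic form.

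For $s\in\R$, define $L_i^s$ by winding the parts of the paths beyond $*$ inside $D_\delta$, so that the rays turn through the angle $s$. For bounded $s$, the thimbles lie in a ball which shrinks to the origin with $\eta$. Polygons with boundary on the $L_i^s$ lie over $*$. So their directed $A_\infty$-algebra $\cA$ does not depend on $s$.

We use the following standard facts; see \cite{Se01}, \cite[Ch.~18]{Se08}, \cite{Se18}, and \cite{GPS} for generation with arbitrary coefficients.
\begin{itemize}
\item[(F1)] The algebra $\cA$ is smooth and proper, and $\cC=\mathrm{Perf}\,\cA$ is independent of the choices. Every graded thimble of a small Morsification defines an object of $\cC$, invariant under isotopy. Distinguished bases give full exceptional collections, Hurwitz moves give mutations, and $K_0(\cC)$ is the lattice of thimbles.
\item[(F2)] For $s$ not close to $2\pi\Z$, the bimodule $\cB_s=\bigoplus_{i,j}CF(L_i^{s+s'},L_j^{s'})$ depends, up to quasi-isomorphism, only on $m=-\lfloor s/2\pi\rfloor$. We call it $U^m$. Then $U^0$ is the diagonal, and $U=U^1$ is $\cA^\vee[-n]$. Floer products give quasi-isomorphisms $U^m\otimes_\cA U^{m'}\to U^{m+m'}$. As a functor, $U$ turns the ray of a thimble through $2\pi$.
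\end{itemize}

\subsection{Compactness}
We will count maps $u$ from a bordered surface $\Sigma$ to $\C^n$, holomorphic for the standard complex structure, with $u(z)\in L_i^{s(z)}$ on the boundary. The \emph{boundary function} $s$ jumps at the \emph{special punctures}, which carry bimodules $\cB_s$. We tacitly make it locally constant near them. All surfaces also carry any number of inputs from $\cA$, as in the Hochschild and bar complexes. These change the angles below by an arbitrarily small amount, and we do not mention them again.

We use inhomogeneous perturbations of size $O(\delta)$. They are supported near $\partial\Sigma$, over $D_\delta$, and in a ball which shrinks with $\delta$. Every solution enters this region near a puncture. So transversality can be achieved, also for the evaluation of jets against countably many semi-algebraic chains, and we only need countably many. We use energy bounds, gluing and the absence of bubbles as usual in the exact setting \cite{Se08}.

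What has to be checked for each moduli space is that the curves do not reach the ends of the thimbles. Each argument involves finitely many moduli problems, and we take $\eta$ and $\delta$ small for these. By continuation, the maps on cohomology do not depend on such choices.

\begin{definition}
A \emph{linear solution} is a bounded holomorphic function $v$ on $\Sigma$ whose boundary values lie on the closed rays prescribed by $s$, and which satisfies the conditions imposed on $F\circ u$ at the interior marked points.
\end{definition}

\begin{lemma}\label{compact}
Consider a compact family of moduli problems, including its broken members. Suppose that no component carries a non-zero linear solution. Then the maps $u$ tend uniformly to $0$ as $\delta\to0$.
\end{lemma}
\begin{proof}
By the maximum principle, the maps stay in $\B$. Take a sequence with $\delta\to0$, and put $v_\delta=F_c\circ u$. A subsequence converges in the interior of each component of the limit surface. Near a boundary point, multiply $v_\delta$ by a holomorphic unit which makes the rays constant. If the ray is $\R_{\geq0}$, the imaginary parts tend to $0$ on the boundary. Hence the boundary values converge locally in $L^2$. The limit is a linear solution, so it is zero.

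We can therefore cut off neighbourhoods of the boundary points, ends and necks by arcs on which $v_\delta$ tends uniformly to $0$. After multiplication by a unit, the boundary of such a piece is mapped into the union of a small disc and finitely many rays. All components of the complement are unbounded, and $v_\delta$ is holomorphic outside the disc. By the open mapping theorem, the piece is mapped into the disc. So $u(\partial\Sigma)$ lies in a part of the thimbles which shrinks to the origin. We conclude by the maximum principle.
\end{proof}

In the boundary orientation, the ray jumps at a special puncture by $-\alpha$, with $0<\alpha<2\pi$. If the puncture carries $\cB_s$, then $\alpha\equiv s$ at an input and $\alpha\equiv-s$ at an output. A linear solution vanishes there to order at least $\alpha/\pi$. Define the \emph{index} $\iota\in\Z$ by
$$2\pi\iota=\int_{\partial\Sigma}ds-\sum\alpha ,$$
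where the integral is taken along the boundary arcs. By the argument principle, a non-zero linear solution has at most $\iota$ interior zeros. If it has $\iota$ of them, then after dividing them out, its argument is the bounded harmonic function with the boundary values determined by $s$. The discs which define Floer products have index $-1$.

\subsection{The closed--open map}
Let $m\geq2$. Consider the unit disc with an output at $-1$ and boundary function
\begin{equation}\label{co}
s(e^{i\omega})=(m-1)\omega+\pi+\omega/4,\qquad|\omega|<\pi .
\end{equation}
The output carries $U^m$, and the index is $m-1$. We constrain the jet of $u$ at $0$ to lie on a chain in $Y_m$. For a non-zero linear solution, $v/z^{m-1}$ would take values in the open left half-plane. This contradicts $\Re y\geq0$. So Lemma \ref{compact} applies, and we obtain
$$\CO:A_m\to HH^*(\cA,U^m).$$
The same argument allows chains in a small neighbourhood of $Y_m$.

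\begin{prop}\label{cube}
Each datum $(W,l)$ with $l>0$ defines a morphism of bimodules $\psi:\cA\to U^l[2\,\mathrm{codim}\,W]$ such that $\psi\otimes U=U\otimes\psi$. Given $r$ such data, let $C_j$ be the cone of $\psi_j$. Then $\CO$ extends to a morphism
$$\Kos_m\to CC^*(\cA,C_1\otimes\dots\otimes C_r\otimes U^m)$$
of complexes filtered by $|J|$. In particular, $\CO$ intertwines $P_{i,e}$ with the corresponding morphism $\psi_{i,e}$.
\end{prop}
\begin{proof}
Choose $r$ disjoint horizontal lines in a strip. For $J\subset J'$, count strips from $U^{m+l_J}$ to $U^{m+l_{J'}}$ with a marked point on the $j$-th line for each $j\in J'\setminus J$, where the jet is constrained to $W_j$. These strips have index $l_{J'\setminus J}-1$ and $l_{J'\setminus J}$ prescribed zeros. So there is no non-zero linear solution, whatever the boundary function. We get a bimodule $\mathcal K$ with graded pieces $U^{m+l_J}$, up to shifts. The case $r=1$, $m=0$ defines $\psi$.

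Next take a disc which defines a Floer product with $r+1$ inputs. Let the $j$-th point move on a line from the $j$-th input to the output. This gives a filtered map $C_1\otimes\dots\otimes C_r\otimes U^m\to\mathcal K$, which is a quasi-isomorphism by (F2). With two inputs and one line, it shows that $\psi\otimes U$ and $U\otimes\psi$ both equal the map $U\to U^{l+1}$ defined by strips.

Finally, extend the segments $[0,a_j]$ in the unit disc to disjoint arcs ending at $-1$, close to the real axis. Given a chain in $\cY_J$ and $J'\supset J$, count discs with this constraint and with further points $t_j$, $j\in J'\setminus J$, on the outer parts of the arcs, constrained to $W_j$. As boundary function, add
$$\sum_{j\in J'}l_j\arg\beta_j,\qquad\beta_j=\frac{z-t_j}{1-\bar t_jz},$$
to \eqref{co}. For a non-zero linear solution, $v/(z^{m-1}\prod\beta_j^{l_j})$ would have argument within $\pi/3$ of $\pi$. Its value at $0$ is $y$, up to a factor of small argument. So Lemma \ref{compact} applies. When a point $t_j$ reaches $a_j$, we get an edge of the cube defining $\Kos_m$. When some of the points reach the output, we get the differential of $\mathcal K$. This gives the required morphism, whose terms with $J'=J$ induce $\CO$.
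\end{proof}

\subsection{The trace formula}
\begin{theorem}[Categorical trace formula]\label{trace}
For every $m\geq2$, the map $\CO:A_m\to HH^*(\cA,U^m)$ is an isomorphism.
\end{theorem}
The target is $HH_*(\cA,U^{m-1})$, up to a shift. So on Euler characteristics, the theorem gives back the trace formula of \cite{DL02,Ni} for $F$.

\begin{proof}
\emph{Step 1: an open--closed map.} Let $m=0$ or $m\geq2$. Consider maps $u$ on $\{|z|\geq r\}$, with a special input at $z=r$ and boundary function
\begin{equation}\label{oc}
s(re^{i\omega})=(m-1)\omega+(\pi-\omega)/4,\qquad0<\omega<2\pi .
\end{equation}
The input carries $U^{m-1}$. At infinity we require $u=p+O(1/z)$, where $p$ is a polynomial of degree $<m$ in a fixed small ball. For $m=0$ this means $p=0$. By the maximum principle, $u$ stays in $\B$ for $r\leq|z|\leq1$, and $u-p=O(r)$ on the unit circle. In what follows, we let $\delta\to0$ first, and then $r\to0$.

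In the coordinate $z/r$, any limit of $F\circ u$ is a linear solution on a disc, of index $1-m$. If $m\geq2$, it is zero. If $m=0$, it has a double zero at infinity, because $u(\infty)$ is the critical point of $F$, and so it is zero again. The proof of Lemma \ref{compact} shows that $u\mapsto p$ is proper on the compactified moduli space.

Let $m\geq2$ and $v=F\circ u$. On $|z|=r$, the function $z^{1-m}v$ has argument within $\pi/3$ of $0$, up to an error which tends to zero with $\delta$. Its mean equals its mean on the unit circle, which is bounded. So the mean of its absolute value is bounded. Hence the Laurent coefficient of $z^{m-1-j}$ in $v$ is $O(r^j)$ for $j\geq1$, and that of $z^{m-1}$ has non-negative real part in the limit. Thus $p$ lies in an arbitrarily small neighbourhood of $Y_m$. Using Lemma \ref{local} and a retraction onto $Y_m$, we obtain
$$\OC:HH_*(\cA,U^{m-1})\to A_m .$$
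For $m=0$ we put $A_0=\F_2$, and $\OC$ counts rigid solutions. The disc \eqref{co} with $m=0$ and no constraint gives the unit $\CO:A_0\to HH^*(\cA)$.

\emph{Step 2: $\CO\circ\OC$ is an isomorphism.} Consider pairs of maps, $u'$ on $\{r\leq|z|\leq\frac12\}$ and $u''$ on $\{\frac12\leq|z|\leq1\}$, with values in $\B$ and boundary functions \eqref{oc} and \eqref{co}. For $\tau\in[0,1]$, impose on their Laurent coefficients along $|z|=\frac12$ the conditions
$$u''_j=\tau u'_j\ \ (j<0),\qquad u''_j=u'_j\ \ (0\leq j<m),\qquad u'_j=\tau u''_j\ \ (j\geq m).$$
The terms containing $\tau$ are compact perturbations, so this is a Fredholm family. For $\tau=0$ it computes $\CO\circ\OC$. For $\tau=1$ it counts annuli.

The estimates of Step 1 apply to $u'$. As $r\to0$, the negative part of $u''$ tends to zero, and its jet tends to $Y_m$ if $m\geq2$. So $u''\to0$, as in Lemma \ref{compact}. Then $u'$ is small on the middle circle, and hence everywhere. Thus the family is compact.

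Now let $r$ increase to $1$. The annulus has index $0$. So a non-zero linear solution has no zeros, and $\arg(v/z^{m-1})$ has the same mean on both boundary circles, modulo $2\pi$. We deform the boundary functions keeping the two prescribed means a distance $\pi$ apart. Near $r=1$, we take them constant and opposite along the two necks. In the limit, the annulus breaks into two discs of index $-1$, joined at two nodes. One defines the product $U^{m-1}\otimes U\to U^m$. The other defines the product of $U^0$ and $U^{m-1}$, with its $U^0$-input dualized.

As in \cite{Ab}, it follows that $\CO\circ\OC$ is the map
$$HH_*(\cA,M)\to HH^*(\cA,M\otimes\cA^\vee),\qquad M=U^{m-1},$$
obtained by dualizing the action of $\cA$ on $M$. This map is an isomorphism for every perfect bimodule $M$. Indeed, it suffices to check this for the free bimodule, where it is the Yoneda lemma. So $\CO$ is surjective. The case $m=0$ gives a class $h_0\in HH_*(\cA,U^{-1})$ with $\OC(h_0)=1$.

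\emph{Step 3: $\CO$ is injective.} Let $a$ be a cycle in $Y_m$, $m\geq2$. Consider maps on $\{|z|\geq r\}$ with input $h_0$ and polynomial part $p$ of degree $<m$, whose jet at a point $b\in[b_0,-r)$ lies on $a$. Here $b_0<0$ is small and $r\ll|b_0|^m$. Put
$$\Omega_b=\Big(\frac{z-r^2/b}{z-b}\Big)^m\frac{dz}{z^m}.$$
Choose the rays so that $v\,\Omega_b/(i\,d\omega)$ has argument $(\pi-\omega)/4$ on $|z|=r$. As $b\to-r$, a disc bubbles off. We modify this argument, keeping it in $[-\pi/4,\pi/4]$, so that it drops by $\pi/4$ along the boundary of the bubble. The node then carries $U^m$.

For $j\geq0$, the residue theorem gives
\begin{equation}\label{res}
\frac1{2\pi i}\oint_{|z|=1}z^jv\,\Omega_b=b^j\,\mathrm{Res}_b(v\,\Omega_b)+\frac1{2\pi i}\oint_{|z|=r}z^jv\,\Omega_b .
\end{equation}
The residue is a positive multiple of $y$. Take $j=0$. Both terms on the right have non-negative real part, and the left side is bounded. So the total mass of $v\,\Omega_b$ on $|z|=r$ is bounded, and then so is the residue. Therefore \eqref{res} is $O(|b_0|)$ for $j\geq1$, and $p$ stays close to $Y_m$.

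We check compactness. If $b/r$ stays bounded, a limit in the coordinate $z/r$ satisfies \eqref{res} for $j=0$ with left side zero, so it vanishes. The same argument applies to the bubble: at its node $\Omega_b$ has a double pole, and $v$ vanishes to order at least $7/4$. If $b/r\to-\infty$, we are in the case $m=0$ of Step 1, provided that the ball containing $p$ was chosen small enough.

So the values of $p$ give a homology near $Y_m$ between the two ends of the family. At $b=b_0$, the boundary function is close to \eqref{oc} for $m=0$. Without the constraint, the moduli space then maps properly to the ball of polynomials, with degree $\OC(h_0)=1$. The jet of $u$ at $b_0$ is close to $p$, and we may deform it linearly to $p$. Hence this end represents $a$.

At the other end, the bubble is a disc of index $m-1$ on which any solution with the prescribed zeros has $\Re y<0$. It can be deformed to \eqref{co} within this class of problems, possibly after turning the half-plane through a multiple of $2\pi$. Such a turn is an automorphism $g$ of $A_m$. So this end depends linearly on $\CO(ga)$. Hence $\CO(ga)=0$ implies $a=0$ in $A_m$.
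\end{proof}

\section{Periodic objects}\label{sec-per}
\begin{definition}
A rational number $\sigma$ is a \emph{slope} of $F$ if there are a non-zero object $G$ of $\cC$ and an integer $l\geq1$ such that $U^lG\cong G[-2l\sigma]$.
\end{definition}

\begin{theorem}\label{periodic}
For almost all reductions and all $\chi$, every exponent of $e_m(F,\chi)$ is a slope of $F$.
\end{theorem}
\begin{proof}
Write $\psi_i=\psi_{i,1}$. Let $C_{i,e}$ be the cone of $\psi_{i,e}$, and $C_i=C_{i,1}$. We view bimodules as functors. The $\psi_{i,e}$ commute with $U$, and hence with all morphisms $G\to U^mG'$.

We first show that an object $G$ on which all $\psi_i$ are nilpotent is zero. By Proposition \ref{fg}(1), Proposition \ref{cube} and Theorem \ref{trace}, the module $\bigoplus_{m\geq2}HH^*(\cA,U^m)$ is finitely generated over $\F_2[\psi_i]_{i\in I}$. So its elements with $m$ large vanish on $G$. In particular, all $\psi_{i,e}$ vanish on $G$ for large $e$. Put $C=\bigotimes_iC_{i,e}[-1]$. The canonical map $CG\to G$ is then a split surjection.

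On the other hand, $HH^*(\cA,C\otimes U^2)=0$, by Proposition \ref{fg}(2), Proposition \ref{cube} and Theorem \ref{trace}. The Serre functor on bimodules sends $\cA$ to $U^2[2n]$. So this group is dual to $\Hom^*(C,\cA)$, up to a shift. Hence the map $CG\to G$ is zero, and $G=0$.

Now $\psi_i^2$ vanishes on every object $C_iG$. The objects on which $\psi_i$ is nilpotent form a triangulated subcategory, stable under $U$. It follows that $\bigotimes_{i\in I}C_i=0$, in any order.

Let $J$ be the set of those $i$ for which $\nu_i/N_i$ is a slope. For $i\notin J$, the functor $C_i$ kills no non-zero object, by the definition of a slope. So already $\bigotimes_{j\in J}C_j=0$.

Write $J=\{1,\dots,r\}$, and put
$$H_j=\bigoplus_{m\geq2}HH^*(\cA,C_j\otimes\dots\otimes C_1\otimes U^m).$$
These modules are finitely generated, and in large degrees $H_j$ contains $H_{j-1}/\psi_jH_{j-1}$. By Nakayama's lemma, the support of $H_j$ in $\mathrm{Proj}\,\F_2[\psi_i]_{i\in I}$ contains $\mathrm{Supp}\,H_{j-1}\cap V(\psi_j)$. Since $H_r=0$ and $H_0=A$, the quotient $A/(P_j)_{j\in J}A$ is finite. We conclude by Proposition \ref{poles}.
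\end{proof}

\section{Stability conditions}\label{sec-stab}
We use stability conditions in the sense of \cite{Br}, with the support property: $\|\gamma\|\leq C|Z(\gamma)|$ for all classes $\gamma\in K_0$ of semistable objects. By Bridgeland's theorem, a deformation of $Z$ lifts uniquely in a neighbourhood whose size depends only on $C$. A \emph{holomorphic family} is a continuous family with holomorphic central charge.

\subsection{A maximum principle}
Consider a holomorphic family over a closed disc, with coordinate $t$. We call $(t,\gamma)$ a \emph{semistable pair} if $\gamma$ is the class of a non-zero object which is semistable at $t$.

\begin{lemma}\label{max}
Let $\Phi(t,v)$ be a smooth real function, convex in $v\in K_0\otimes\C$, and put $\Phi_\gamma(t)=\Phi(t,\gamma/Z_t(\gamma))$. Suppose that the supremum of $\Phi_\gamma(t)$ over all semistable pairs exceeds the supremum over those with $t$ on the boundary. Then it is approached by interior semistable pairs with $\Delta\Phi_\gamma(t)\leq0$.
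\end{lemma}
\begin{proof}
By the support property, only finitely many classes occur in semistable pairs with bounded $|Z|$. Suppose that $t_j\to t$, and that $E_j$ is semistable at $t_j$, of a fixed class. The Harder--Narasimhan factors of $E_j$ at $t$ have classes in a finite set, and the differences of their phases tend to zero. So $E_j$ is semistable at $t$ for large $j$. Applying this to factors, we also see that an object which is stable at $t$ is semistable near $t$.

Hence $\Phi_\gamma(t)-\varepsilon\log|Z_t(\gamma)|$ attains its maximum on semistable pairs. For small $\varepsilon>0$, it does so at an interior pair. An object representing this pair is stable. Otherwise, $\gamma/Z_t(\gamma)$ would be a convex combination of the corresponding vectors of its Jordan--H\"older factors. These have smaller $|Z_t|$, so one of them would give a larger value. Thus, for this $\gamma$, we have a local maximum in $t$. It remains to note that $\log|Z_t(\gamma)|$ is harmonic.
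\end{proof}

\begin{cor}\label{maxcor}
If $\ell_t$ is a holomorphic family of linear maps on $K_0\otimes\C$, the supremum of $\|\ell_t(\gamma)\|/|Z_t(\gamma)|$ over semistable pairs is approached on the boundary.
\end{cor}
\begin{proof}
Take $\Phi=\|\ell_t(v)\|^2+\varepsilon|t|^2$.
\end{proof}

\begin{prop}\label{hartogs}
Let $Z_c$ be holomorphic near the closed unit ball of $\C^2$. Then any lift of $Z_c$ to a family of stability conditions near the unit sphere extends uniquely to the ball.
\end{prop}
\begin{proof}
Let $r$ be minimal such that the family extends to the shell $r<|c|\leq1$. Each point $c$ of the shell is the center of a disc in the shell with boundary on the unit sphere: take the affine complex line through $c$ orthogonal to $c$. By Corollary \ref{maxcor}, the constant in the support property is bounded on the shell. So the family extends to a ball of uniform radius around each of its points. After shrinking this radius by a fixed factor, the extensions agree on overlaps, because nearby points of the shell are joined by a short path in the shell. Hence $r=0$, and the family extends over the origin.
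\end{proof}

\begin{lemma}\label{speed}
For each $d$ there is a constant $C_d$ with the following property. Consider a holomorphic family over the unit disc, and let $\Lambda\geq1$. Suppose that
$$|Z^{(d)}_t(\gamma)|\leq\sum_{j<d}\Lambda^{d-j}|Z^{(j)}_t(\gamma)|$$
for all semistable pairs. Then $|Z_0^{(j)}(\gamma)|\leq(C_d\Lambda)^j|Z_0(\gamma)|$ for $j<d$ and all $\gamma$ semistable at $0$.
\end{lemma}
\begin{proof}
Let $S(t)$ be the supremum of $|Z_t^{(j)}(\gamma)/Z_t(\gamma)|^{1/j}$ over $0<j<d$ and all $\gamma$ semistable at $t$. This function is locally bounded. Suppose that $S(0)>C_d\Lambda$, where $C_d\gg R\gg1$ are constants to be chosen. Starting from $0$, move to a point within distance $R/S$ where $S$ is more than twice as large, as long as there is one. The process stops at a point $t_0$ with $|t_0|<1/2$.

Use the coordinate $\tau=S(t_0)(t-t_0)$ on $|\tau|\leq R$. Put $p_j=Z^{(j)}/Z$ in this coordinate, and $p=(p_1,\dots,p_{d-1})$. On semistable pairs, $|p_j|\leq2^j$ for $j<d$, and $|p_d|=O(1/C_d)$. The supremum of $|p|$ at $\tau=0$ is at least $1$.

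We have $p_j'=p_{j+1}-p_1p_j$. If $p'=0$ and $p_d=0$, then $p=0$. By compactness, for large $C_d$ there is $\varepsilon>0$, depending only on $d$, such that $|p|\geq1/2$ implies $|p'|\geq\varepsilon$. At such pairs, $|p|^2-4^d|\tau|^2/R^2$ has positive Laplacian if $R$ is large. On the boundary it is negative. This contradicts Lemma \ref{max}.
\end{proof}

\subsection{Oscillatory integrals}
Let $\cD=\cC^{op}$. In this category the conventions are those of \cite{Jo}: a graded Lagrangian carries a function $\vartheta$ with $e^{-i\pi\vartheta}dx>0$ on it, and the shift adds $1$ to $\vartheta$. An object of slope $\sigma$ satisfies $U^lG\cong G[2l\sigma]$ in $\cD$.

For $\theta\in\R$, we identify $\cD$ by rotation with the category of thimbles ending at $\eta e^{i\theta}$. Then
$$K_0(\cD)=H_n\big(\B\cap\{|F|\leq\eta\},\ \B\cap\{F=\eta e^{i\theta}\};\Z\big).$$
Let $c$ range over the small polynomials of degree at most some large bound. For $\lambda=e^w$ with $|\Im w+\theta|\leq1$, and a polynomial $g$, put
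$$Z(\gamma;g)=\int_\gamma g\,e^{-\lambda F_c}dx,\qquad Z(\gamma)=Z(\gamma;1).$$
For fixed $\theta$, these functions are holomorphic in $(c,w)$. Critical points of $F_c$ are always taken in $\B$.

We call $(c,\Im w)$ \emph{generic} if $F_c$ is Morse and the critical values of $\lambda F_c$ have distinct imaginary parts. The \emph{horizontal thimbles}, over paths on which $\lambda F_c$ starts out to the right, then form an exceptional collection. Its morphisms go from upper to lower thimbles. By stationary phase, such a thimble $T$ at a critical point $p$ satisfies
\begin{equation}\label{phase}
\tfrac1\pi\arg Z(T)=\vartheta_T(p)-\tfrac1\pi\Im(\lambda F_c(p))+o(1)\qquad(\Re w\to\infty).
\end{equation}
A family of stability conditions with central charge $Z$ is \emph{standard} if, for each generic $(c,\Im w)$ and all sufficiently large $\Re w$, the horizontal thimbles are stable with the phases \eqref{phase}.

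Shift these thimbles into a unit interval of phases. Then all morphisms between distinct ones have large positive degree, so they generate the heart. Hence a standard family is unique, on any domain of the form $V\times\{\Re w>w_0\}$ with $V$ an open set of parameters $(c,\Im w,\theta)$.

\begin{prop}\label{glue}
Suppose that all critical points of $F_{c_0}$ are of type $A_1$ or $A_2$. Then every point $(c_0,\Im w,\theta)$ has a neighbourhood over which a standard family exists for large $\Re w$. For every $g$, the ratio $Z(\gamma;g)/Z(\gamma)$ is bounded on its semistable classes.
\end{prop}
\begin{proof}
\emph{Step 1: a single critical point.} Below, $\varepsilon$ is as small as we like if the neighbourhood is small and $\Re w$ is large. Each critical point $p$ of $F_{c_0}$ gives a subcategory $\cD_p$, generated by the one or two thimbles arising from $p$, continued along a fixed path on which $\Re(\lambda F_c)$ increases. We claim that $\cD_p$ has a standard family such that its stable objects are shifts of objects $S$ in a fixed list of at most three, and
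\begin{equation}\label{est}
\log Z(S)=-\lambda F_{c_0}(p)+O(\varepsilon|\lambda|),\qquad Z(S;g)=O(Z(S))
\end{equation}
whenever $S$ is stable. Here $\Im\log Z(S)$ is $\pi$ times the phase. For $A_1$ this is stationary phase.

For $A_2$, write $F_c=x_1^3/3-\alpha(c)x_1+x_2^2+\dots+x_n^2+\beta(c)$ in local coordinates, and put $a=\lambda^{2/3}\alpha(c)$ and $\zeta=e^{2\pi i/3}$. The three Airy contours, graded in order of increasing direction, give objects $T_j$, $j\in\Z$. They satisfy $T_{j+3}=T_j[1]$ and form triangles $T_j\to T_{j+1}\to T_{j+2}\to T_j[1]$. Put $\mathrm{Ai}_j(a)=e^{i\pi j/3}\mathrm{Ai}(\zeta^{-j}a)$. By \cite{CFU},
$$Z(T_j;g)=\mathrm{const}\cdot\lambda^{1/6-n/2}e^{-\lambda\beta(c)}\,\mathrm{Ai}_j(a)\,\big(g(p)+O(\varepsilon)\big)$$
in each closed sector which avoids the zeros of $\mathrm{Ai}_j$.

Any choice of masses and of phases $\varphi_0,\varphi_2$ for $T_0,T_2$ with $\varphi_2-\varphi_0<1$ defines a stability condition on $\cD_p$. In it, $T_0$ and $T_2$ are stable, and $T_1$ is stable iff $\varphi_2>\varphi_0$. On the sector $-2\pi/3\leq\arg a\leq0$, the functions $\mathrm{Ai}_0$ and $\mathrm{Ai}_2$ have no zeros. For $a\geq0$ we have $2\,\mathrm{Ai}_2/\mathrm{Ai}_0=-1+i\,\mathrm{Bi}/\mathrm{Ai}$, with argument in $(\pi/2,2\pi/3]$. The same holds on the other boundary ray, by symmetry. At infinity the argument is $\pi/2+\frac43\Im a^{3/2}+o(1)\leq\pi/2+o(1)$. So it is at most $2\pi/3$ on the whole sector, and $Z$ defines stability conditions there.

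We treat the two other sectors by rotation. On the common rays all $T_j$ are stable, with the same phases for both constructions, so the families glue. In the interior of the first sector, the horizontal thimbles are $T_0$ and $T_2$. Their phases agree with \eqref{phase}: for $T_j$ this holds on the ray $\zeta^{-j}a>0$ by reflection symmetry, and then by continuity. This proves the claim.

\emph{Step 2: gluing.} At given parameters, choose $\varphi\in\R$ at distance at least $1/(10\mu)$ from the phases of all stable objects of all $\cD_p$. The phases in $(\varphi,\varphi+1]$ give a heart of finite length in each $\cD_p$. By the \emph{length} of an object, we mean the total length of its cohomology objects. Each fixed object of $\cD_p$ has length bounded independently of the parameters.

Order the critical points $p$ by the real part of $e^{i\Im w}F_{c_0}(p)$, taken at the center of the neighbourhood. Let $\cN_{\geq b}$ and $\cN_{>b}$ be the admissible subcategories generated by the $\cD_p$ with real part $\geq b$ and $>b$. The quotient $\cN_{\geq b}/\cN_{>b}$ has a semi-orthogonal decomposition into the $\cD_p$ with real part $b$. Two of these are orthogonal if their critical values are equal. Otherwise, morphisms go from the upper one to the lower one, and by \eqref{est} those between simple objects have large positive degree. So the simple objects of these $\cD_p$ are the simple objects of a heart in the quotient.

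Glue these t-structures by \cite[1.4.10]{BBD}, in order of decreasing $b$. We obtain a heart $\mathcal H_\varphi$ of finite length. Its simple objects are the intermediate extensions $j_{!*}S$ of the simple objects $S$ of the $\cD_p$.

We claim that their classes are bounded, and that each fixed object has bounded length. Up to shift, $j_!S$ belongs to a finite list. It differs from $j_{!*}S$ by a truncation of $i^!j_!S\in\cN_{>b}$ \cite[1.4.23]{BBD}, which has bounded length by induction. Every fixed object of $\cN_{\geq b}$ is an extension of a fixed object of $\cN_{>b}$ and a bounded number of shifts of objects $j_!S$. The claim follows.

So the classes of $j_{!*}S$ and $S$ differ by a bounded element of $K_0(\cN_{>b})$, whose periods are exponentially smaller than $Z(S)$. Hence
$$Z(j_{!*}S)=Z(S)(1+o(1)),\qquad Z(j_{!*}S;g)=O(Z(S)).$$
The central charges of the simple objects therefore lie in the half-plane of phases $(\varphi,\varphi+1)$, at a uniform angle from its boundary. This gives a stability condition, with the support property and the asserted bound.

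It does not depend on $\varphi$. Indeed, if $\varphi<\varphi'<\varphi+1$, then $\mathcal H_{\varphi'}$ is a tilt of $\mathcal H_\varphi$. The torsion class lies in both hearts, so its non-zero objects have argument $>\pi\varphi'$. Those of the torsion-free class have argument $\leq\pi\varphi'$. So this is the tilt at phase $\varphi'$. Since $\mathcal H_\varphi$ is locally constant in the parameters, we get a continuous family.

Finally, at generic parameters with $\Re w$ large, the t-structure generated by the shifted horizontal thimbles induces our t-structures on all quotients $\cN_{\geq b}/\cN_{>b}$. So it is the glued one \cite[1.4.12]{BBD}, and the family is standard.
\end{proof}

\begin{theorem}\label{stab}
For small $c$ and large $\Re w$, there is a continuous family of stability conditions on $\cD$ with central charge $Z$, with the following properties.
\begin{enumerate}
\item The phases of an object $G$ at $(c,w-2\pi i,\theta+2\pi)$ are those of $UG$ at $(c,w,\theta)$.
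\item Let $u_1,\dots,u_\mu$ be the critical values of $F_c$, with multiplicities. For $\theta$ in a bounded set, all semistable classes satisfy
$$\|\gamma\|\leq C\,|\lambda|^{n\mu/2}\,\big|e^{\lambda\sum u_i}\big|\,\Pi^{\mu-1}\,|Z(\gamma)| .$$
Here $\Pi$ is the norm of the matrix $(Z(\gamma_i;g_j))$, for fixed bases $\gamma_i$ of $K_0(\cD)$ and $g_j$ of the Milnor algebra.
\end{enumerate}
\end{theorem}
\begin{proof}
The set of $c$ for which $F_c$ has a critical point worse than $A_2$ has codimension at least $2$. Choose a complex $2$-plane through $0$ and a small sphere around $0$ in it which avoids this set. By Proposition \ref{glue}, compactness and uniqueness, there is a standard family near the sphere for large $\Re w$. Apply Proposition \ref{hartogs} to this plane and its small translates. The extension is continuous in all parameters by Bridgeland's theorem, and (1) holds by uniqueness.

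By Corollary \ref{maxcor}, $Z(\gamma;g_j)/Z(\gamma)$ is bounded on all semistable classes. By Cramer's rule, it remains to show that
$$\lambda^{n\mu/2}e^{\lambda\sum u_i}\det(Z(\gamma_i;g_j))$$
is bounded away from zero. Where $F_c$ is Morse, stationary phase shows that this expression converges locally uniformly to a constant times
$$\det(g_j(p_i))\prod_i\mathrm{Hess}\,F_c(p_i)^{-1/2}.$$
By the maximum principle, it converges uniformly near $c=0$. The square of the last expression is the discriminant of the residue pairing, which does not vanish at $c=0$.
\end{proof}

\section{Slopes and the Bernstein--Sato polynomial}\label{sec-bern}
Let $f\in k[x]$ be a non-zero polynomial with $f(0)=0$ and $df(0)=0$. Let $b$ be its local Bernstein--Sato polynomial at the origin. Let $h$ be a form of degree $M$ whose coefficients are algebraically independent over $k$, and put $F=f+h$. By Bertini's theorem, the origin is the unique singular point of $F=0$. So the preceding sections apply, over the field generated by $k$ and the coefficients of $h$.

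\begin{theorem}\label{slopes}
There is a finite set $\mathcal E\subset\R$, depending only on $f$, such that for large $M$ every slope of $F$ has the form $\sigma+\beta/M$, with $b(-\sigma)=0$ and $\beta\in\mathcal E$.
\end{theorem}
\begin{proof}
\emph{Step 1: bounds for derivatives.} Near the origin we have
\begin{equation}\label{loj}
|F|\leq C|x|\,|\nabla F|,\qquad|x|^M\leq C|x|\,|\nabla F| .
\end{equation}
The first inequality follows from the curve selection lemma. The second is a case of Teissier's idealistic Bertini theorem \cite{Te}. To see it, take a log resolution of $F\cdot(x_1,\dots,x_n)$. The derivative with respect to the coefficient of $x^\alpha$ in $h$ lifts locally to a logarithmic derivation $D$ with $D(F)=0$. So $x^\alpha=-\sum D(x_i)\partial_iF$, and $D(x_i)=O(|x|)$.

We apply Theorem \ref{stab} with $\lambda F_c=\lambda F-\lambda^{1/M}\xi\cdot x$, where $\xi\in\C^n$, $|\xi|\leq1$, and $\theta$ is bounded. By \eqref{loj}, the critical points satisfy $|x|=O(|\lambda|^{-1/M})$, and the critical values of $\lambda F_c$ are bounded. So $K_0(\cD)$ is generated by cycles on which $\Re(\lambda F_c)\geq-C$. By semi-algebraic triviality, we can take them from finitely many semi-algebraic families, and then their volumes are bounded. Thus $Z(\gamma;g)=O(\|\gamma\|)$, and Theorem \ref{stab}(2) gives
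$$\|\gamma\|\leq C|\lambda|^{n\mu/2}|Z(\gamma)|$$
for semistable $\gamma$.

By Cauchy's estimates, each derivative of $Z(\gamma)$ in $(w,\xi)$ is $O(|\lambda|^{n\mu/2}|Z(\gamma)|)$ on semistable classes, whatever its order. Apply Lemma \ref{speed} along lines, with $d$ large and $\Lambda=C|\lambda|^{n\mu/2d}$. For all $j$, $\alpha$ and $\varepsilon>0$, we get
\begin{equation}\label{moments}
\partial_w^j\partial_\xi^\alpha Z(\gamma)=O(|\lambda|^\varepsilon|Z(\gamma)|)
\end{equation}
on semistable classes, at $\xi=0$ and for $|\Im w+\theta|\leq1/2$. From now on, $\xi=0$.

\emph{Step 2: an approximate differential equation.} Let $\mathsf D$ be the Weyl algebra, $E=\sum x_i\partial_i$, and let $\mathsf D_+$ be the span of the $x^\alpha\partial^{\alpha'}$ with $|\alpha|>|\alpha'|$. By the definition of $b$,
$$b(s)f^s\in\mathsf D_+[s]f^s+\mathsf D[s]f^{s+1}.$$
The module $\mathsf D[s]f^s/\mathsf D[s]f^{s+1}$ is holonomic \cite{Ka76}. So its element $f^s$ has a $b$-function along the origin \cite[5.1.2]{SST}. That is, there is a non-zero polynomial $b'$ with
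$$b'(E)f^s\in\mathsf D_+f^s+\mathsf D[s]f^{s+1}.$$
The Laplace transform turns these into identities for $e^{-\lambda f}$: it replaces $f^s$ by $e^{-\lambda f}$, $s$ by $\partial_w$, and $f^{s+1}$ by $-\lambda^{-1}\partial_we^{-\lambda f}$.

Give $x_i,\partial_i,\lambda^{-1},\partial_w$ the weights $1/M,-1/M,1,0$. For large $M$, the two identities say that $b(\partial_w)$ and $b'(E)$ act on $e^{-\lambda f}$ as sums of operators of positive weight. The same then holds for every element of the ideal they generate in $\C[\partial_w,E]$. Put $\Theta=\partial_w-(E+n)/M$. This ideal contains $B(\Theta)$, for a polynomial $B$ of degree at least $2$ whose roots are the numbers
\begin{equation}\label{roots}
s_0-(e_0+n)/M,\qquad b(s_0)=0,\quad b'(e_0)=0 .
\end{equation}

Multiply the resulting identity by $e^{-\lambda h}$ and integrate over $\gamma$. Boundary terms are $O(e^{-\varepsilon|\lambda|}\|\gamma\|)$ for some $\varepsilon>0$. Since $\partial_we^{-\lambda h}=(E/M)e^{-\lambda h}$, the operator $\Theta$ becomes $\partial_w$. Since $\lambda h$ has weight $0$, integration by parts preserves weights. So up to boundary terms, $B(\partial_w)Z(\gamma)$ is a linear combination of expressions
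$$\partial_w^j\big(\lambda^aZ(\gamma;x^\alpha)\big)=\partial_w^j\big(\lambda^{a-|\alpha|/M}\partial_\xi^\alpha Z(\gamma)\big),\qquad a<|\alpha|/M .$$
By \eqref{moments}, uniformly on semistable classes,
\begin{equation}\label{ode}
B(\partial_w)Z(\gamma)=o(|Z(\gamma)|)\qquad(\Re w\to\infty).
\end{equation}
Lemma \ref{speed} now shows that $\partial_wZ(\gamma)/Z(\gamma)$ is bounded on semistable classes, for $|\Im w+\theta|\leq1/4$. Hence the extreme phases $\varphi^\pm$ and the logarithm of the mass of any object are Lipschitz in $w$, with a uniform constant \cite[\S8]{Br}. Their dependence on $\theta$ is exponentially small.

\emph{Step 3: the phase of a periodic object.} Let $G$ be a non-zero object of slope $\tau$. With $\theta=-\Im w$, put
$$H(w)=\pi\varphi^+_w(G)+\tau\Im w .$$
By Theorem \ref{stab}(1), $H$ is periodic in $\Im w$. It is also Lipschitz.

For fixed $\theta$, the function $\varphi^+_w(G)$ is subharmonic. Indeed, a stable object of maximal phase mapping non-trivially to $G$ stays semistable nearby, and its phase is a harmonic function touching $\varphi^+_w(G)$ from below. So every limit of translates $H(t+w)-H(t)$, for real $t\to\infty$, is subharmonic, periodic and Lipschitz on $\C$. Such a function has finite Riesz mass on a period strip. Hence a further limit of its translates is harmonic, and so of the form $a\Re w$. Choose $t_j\to\infty$ with $H(t_j+w)-H(t_j)\to a\Re w$.

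Take $\theta=0$, and let $G_j$ be the first Harder--Narasimhan factor of $G$ at $t_j$. The functions
$$Z_{t_j+w}(G_j)/Z_{t_j}(G_j)$$
are bounded near $w=0$, by the estimate for masses. Let $\Psi(w)$ be a limit of them. For $w$ in a small fixed disc, the phases of $G_j$ stay close together, and the triangle defining $G_j$ gives $\varphi^+(G_j)\leq\varphi^+(G)$. Therefore
$$\arg\Psi(w)+\tau\Im w\leq a\Re w ,$$
with equality at $0$. Both sides are harmonic, so $\Psi(w)=e^{(-\tau+ia)w}$. By \eqref{ode}, $B(-\tau+ia)=0$. Taking real parts in \eqref{roots}, we obtain the theorem, with $\mathcal E=\{\Re e_0+n\mid b'(e_0)=0\}$.
\end{proof}

\section{The monodromy conjecture}\label{sec-main}
\subsection{The local case}
\begin{theorem}\label{mainlocal}
Let $f\in k[x]$ be non-zero, with $f(0)=0$. For almost all reductions and all $\chi$, the real part of every pole of $Z(f,\chi;q^{-s})$ is a root of the local Bernstein--Sato polynomial $b$ of $f$ at the origin.
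\end{theorem}
\begin{proof}
Since $b(-1)=0$, we may assume that $f$ is singular at the origin. It suffices to show that $b(-\sigma)=0$ for every exponent $\sigma$ of $e_m(f,\chi)$.

Let $e(m,j)$ be the part of the integral $e_m(f,\chi)$ where $\ord x=j$, and let $G(m,j)$ be the part where $\ord x>j$. Choose a log resolution of $f\cdot(x_1,\dots,x_n)$. Denote its numerical data by $(N_i,\nu_i)$, and the multiplicities of the maximal ideal by $d_i$. Denef's formula writes $e(m,j)$ as a finite sum of terms
$$\sum_{\kappa_i\geq1,\ \sum d_i\kappa_i=j}q^{-\sum\nu_i\kappa_i}\;g\big(m-\textstyle\sum N_i\kappa_i\big).$$
Here $i$ runs over a non-empty set of indices with $d_i>0$. The function $g$ accounts for the divisors with $d_i=0$, and is an exponential polynomial on the integers $\geq2$. So there is $M_0$ such that $e(m,j)$ is an exponential polynomial in $(m,j)$ for $j\geq1$, $m\geq M_0j+2$. Summing over $j$, we find
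$$G(m,j)=\sum_{a,a'}P_{a,a'}(m,j)\,a^m(a')^j\qquad(j\geq0,\ m\geq M_0j+2).$$
The number of terms and their degrees are bounded independently of $q$ and $\chi$. The pairs $(-\log_q|a|,-\log_q|a'|)$ lie in a fixed finite set $\mathcal S\subset\Q^2$. For $(\sigma,\beta)\in\mathcal S$, let $G_{\sigma,\beta}$ be the corresponding part of $G$.

Fix $M$, large in terms of these bounds, $\mathcal S$, $b$ and $\mathcal E$. Let $F=f+h$ be as in Section \ref{sec-bern}. Almost every reduction of $f$ extends to a reduction of $F$, over the same field, for which Theorem \ref{periodic} holds and a resolution of $F$ has good reduction. Indeed, we only have to choose the coefficients of $h$ outside a hypersurface of bounded degree. We claim that
\begin{equation}\label{compare}
e_m(F,\chi)=G(m,j)\qquad\text{for }m=Mj+r,\ 2\leq r\leq M .
\end{equation}
By Denef's formula, the left side does not change if we add $zh'$ to $h$, where $h'$ is a form of degree $M$ over $\F_q[[z]]$. Average over $h'$. If $\ord x\leq j$, then $zh'(x)$ is uniformly distributed in an ideal containing $z^{m-1}$. So the average of the integrand is zero, since $\chi^*$ has sum zero. If $\ord x>j$, then $F(x)+zh'(x)\equiv f(x)\bmod z^m$. This proves \eqref{compare}.

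Now let $\sigma$ be an exponent of $e_m(f,\chi)=G(m,0)$. Then $G_{\sigma,\beta}\neq0$ for some $\beta$. A non-zero exponential polynomial of bounded order cannot vanish at $M-1$ consecutive integers. So for some $r$, the sequence $j\mapsto G_{\sigma,\beta}(Mj+r,j)$ is non-zero. The numbers $M\sigma+\beta$ are distinct for distinct elements of $\mathcal S$. By \eqref{compare}, $\sigma+\beta/M$ is therefore an exponent of $e_m(F,\chi)$.

By Theorem \ref{periodic}, it is a slope of $F$. By Theorem \ref{slopes}, we have $\sigma+\beta/M=\sigma'+\beta'/M$, with $b(-\sigma')=0$ and $\beta'\in\mathcal E$. All four numbers lie in finite sets which do not depend on $M$. Since $M$ is large, $\sigma=\sigma'$.
\end{proof}

\subsection{The $p$-adic and topological zeta functions}
\begin{theorem}[Strong monodromy conjecture]\label{main}
Let $f$ be a non-constant polynomial over a number field $k$. For all but finitely many primes $p$, every $p$-adic field $K\supset k$, every $a\in R^n$ and every character $\chi$ of $R^\times$, the real part of every pole of $Z_a(f,\chi;s)$ is a root of $b_f$.
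\end{theorem}
\begin{proof}
Let $V$ be an irreducible subvariety of the hypersurface $f=0$. Embed $k(V)$ in $\C$, and apply Theorem \ref{mainlocal} to the translate of $f$ by the generic point of $V$. Its local Bernstein--Sato polynomial divides $b_f$. We obtain the assertion over $\F_q((z))$ at all $\F_q$-points of a dense open subscheme of the closure of $V$ over the integers of $k$. By Noetherian induction, it holds at all $\F_q$-points of $f=0$, outside finitely many characteristics.

For almost all $p$, the function $Z_a(f,\chi;s)$ has no poles unless $f(a)\in\mathfrak p$ and $\chi$ is trivial on $1+\mathfrak p$. In that case it is given by Denef's formula, and so agrees with its counterpart over $\F_q((z))$ \cite[3.3, 3.4]{De}.
\end{proof}

\begin{cor}\label{top}
Let $f$ be a non-constant complex polynomial. Every pole $s_0$ of its topological zeta function is a root of $b_f$. Every pole of its local topological zeta function at a point is a root of the local Bernstein--Sato polynomial. In both cases, $\exp(2\pi is_0)$ is an eigenvalue of the monodromy at some point of $f^{-1}(0)$.
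\end{cor}
\begin{proof}
A general specialization to a number field preserves the numerical data of a resolution, the Euler characteristics of its strata, and the functional equation for the Bernstein--Sato polynomial. Over a number field, a pole of the topological zeta function is a pole of the $p$-adic zeta function for almost all $p$ and suitable unramified extensions \cite[\S2]{DL92}. So Theorems \ref{mainlocal} and \ref{main} apply. The last assertion is the theorem of Malgrange and Kashiwara \cite{Ma,Ka83}.
\end{proof}

\end{document}
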